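\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\title[A Nullstellensatz for limit groups]{A Nullstellensatz for surface groups and limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study group algebras that satisfy the one-sided Nullstellensatz:
every finitely generated left ideal, or submodule of a finite free
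module, is determined by its zeros in finite-dimensional
representations. This is classical for free groups and abelian groups.
We prove it over every field for all limit groups, and hence for all
surface groups. A finitely generated residually free group has the
property only if it is a limit group.

For a nonabelian limit group, the zeros in irreducible representations
cut out the semiprime hull. This hull is finitely generated, and
finitely presented semiprime modules are finite direct sums of prime
modules.

The main theorem strengthens the subgroup separability theorems of
Scott and Wilton. For limit groups it also solves the submodule
membership problem, gives dense periodic points in linear subshifts of
finite type, and shows that the homology of finite covers detects
homotopy equivalences.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Linearly separable groups}

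Over an affine commutative algebra, every finitely generated module
embeds in a product of finite-dimensional modules. The same holds for
finitely presented modules over a free algebra \cite{Lewin,RR}, where
the statement is known as Bergman's Nullstellensatz \cite{HM}.
Cimpri\v c \cite[Theorems~C and~D]{C} determined what irreducible
representations detect over affine PI algebras and free algebras. His
proofs use a large centre in the first case and free submodules of
finite codimension in the second. Neither tool is available for the
group algebra of a closed surface of genus at least two. We prove the
Nullstellensatz for these algebras and for a much larger class.

Throughout, $k$ is a field, groups are finitely generated, and modules
are left modules. A subspace is \emph{cofinite} if it has finite
codimension. A module is \emph{residually finite-dimensional} if its
cofinite submodules intersect in zero. We call a group $G$
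\emph{linearly separable} over $k$ if every finitely presented
$kG$-module is residually finite-dimensional.

As in \cite{C}, a \emph{point} is a pair $(\pi,v)$, where $\pi$ is a
representation of $G$ on a finite-dimensional $k$-space $V$ and
$v\in V^n$. It defines an evaluation map
\[
 \varepsilon_{\pi,v}\colon(kG)^n\longrightarrow V,\qquad
 (p_1,\ldots,p_n)\longmapsto\sum_j\pi(p_j)v_j .
\]
Every homomorphism from $(kG)^n$ to a finite-dimensional module has
this form. So $G$ is linearly separable if and only if
\begin{equation}\label{eq:nss}
 N=\bigl\{p\in(kG)^n:\varepsilon_{\pi,v}(p)=0
 \text{ whenever }\varepsilon_{\pi,v}(N)=0\bigr\}
\end{equation}
for all $n$ and all finitely generated submodules $N\subseteq(kG)^n$.

\begin{question}\label{qu:main}
For which groups does the Nullstellensatz \eqref{eq:nss} hold?
\end{question}

A group is \emph{residually free} if every nontrivial element survives
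in a homomorphism to a free group. It is a \emph{limit group} if every
finite subset is mapped injectively by such a homomorphism. Free
groups, free abelian groups and orientable surface groups are limit
groups \cite{GB,CG}. Our first result answers Question~\ref{qu:main}
for all residually free groups.

\begin{mainthm}\label{thm:main}
Let $k$ be any field.
\begin{enumerate}
\item Every limit group is linearly separable over $k$. So is every
group with a limit subgroup of finite index. In particular,
\eqref{eq:nss} holds for all surface groups and all finitely generated
Fuchsian groups.
\item A finitely generated residually free group that is linearly
separable over $k$ is a limit group.
\end{enumerate}
\end{mainthm}

Applied to permutation modules, part~(1) gives the theorems of Scott
\cite{Scott} and Wilton \cite{Wilton} that finitely generated subgroups
of surface groups and of limit groups are intersections of subgroups
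of finite index. Linear separability is strictly stronger. The group
$F_2\times\Z$ is subgroup separable \cite{AG}, but it is not linearly
separable over any field (Example~\ref{ex:product}).

\subsection{Irreducible points}

We use the terminology of \cite[Definition~2.1]{C}. A nonzero module
is \emph{prime} if all its nonzero submodules have the same
annihilator. A module $M$ is \emph{semiprime} if $L\cap\Ann(L)M=0$ for
all submodules $L$. A submodule is prime or semiprime if the quotient
by it is. We write $\rad N$ for the smallest semiprime submodule
containing $N$.

\begin{mainthm}\label{thm:irreducible}
Let $R$ be the group algebra of a nonabelian limit group over any
field.
\begin{enumerate}
\item Every finitely presented $R$-module $M$ has a largest
finite-dimensional submodule $D$. Every element of $M\setminus D$
survives in a finite-dimensional simple quotient of $M$.
\item Every finitely presented semiprime $R$-module is a finite direct
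sum of prime modules and a subdirect product of finite-dimensional
simple modules.
\item If $N\subseteq R^n$ is finitely generated, then $\rad N/N$ is
finite-dimensional, $\rad N$ is finitely generated, and
\[
 \rad N=\bigl\{p\in R^n:\varepsilon_{\pi,v}(p)=0\text{ whenever $\pi$
 is irreducible and }\varepsilon_{\pi,v}(N)=0\bigr\}.
\]
\end{enumerate}
\end{mainthm}

Parts~(2) and~(3) are the conclusions obtained for free algebras in
\cite[Theorem~D]{C}, apart from the algorithm given there. Semiprime
submodules over countably generated algebras are always intersections
of prime ones \cite{C2}. That result says nothing about the number of
primes or about finite-dimensional quotients.

\subsection{Consequences}

For a finite field $k$, a \emph{linear subshift of finite type} is the
set of functions $G\to k^n$ that satisfy finitely many homogeneous
linear equations together with all their translates.

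\begin{mainthm}\label{thm:applications}
Let $G$ have a limit subgroup of finite index.
\begin{enumerate}
\item If $k$ is finite or $k=\Q$, membership in finitely generated
submodules of $(kG)^n$ is decidable.
\item In every linear subshift of finite type on $G$, the points with
finite orbit are dense.
\item Every nonzero finitely presented $\Z G$-module has a nonzero
finite quotient.
\item Let $f\colon X\to Y$ be a map of finite connected CW complexes
that induces an isomorphism $\pi_1X\cong\pi_1Y=G$. If $f$ induces
isomorphisms on the integral homology of all corresponding finite
covers, then $f$ is a homotopy equivalence.
\end{enumerate}
\end{mainthm}

For $\Z^d$, part~(2) is due to Kitchens and Schmidt \cite{KS}.
Linearity is essential, since surface groups carry nonempty subshifts
of finite type without periodic points \cite{CGS}. Part~(3) cannot be
improved to residual finiteness, even for $F_2$
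(Example~\ref{ex:product}). For polycyclic groups that improvement is
the theorem of Jategaonkar and Roseblade \cite{Jat,Ros}.

\subsection{Related work and organization}

We know of no earlier proof of \eqref{eq:nss} for a closed hyperbolic
surface group. Our outline comes from the work on subgroup separability
in \cite{BBS,Wilton}: first make the data along the edge groups finite,
then complete them to a finite action. The first step is a module
analogue of Dehn filling \cite{Osin}. Decomposing modules along trees
goes back to Waldhausen \cite{Wald} and \AA berg \cite{Aberg}.
Arguments with extremal vertices in group rings appear in \cite{AD}.

The second step has a difficulty that does not arise for permutations.
A finite orbit always has an invariant complement, but a
finite-dimensional submodule need not. We obtain complements from a
filtration that replaces Lewin's theorem \cite[Theorem~2]{Lewin}
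(Definition~\ref{def:layered} and Theorem~\ref{thm:tower}). We do not
treat real submodules and unitary points, which are the subject of
\cite[Theorem~E]{C} for free algebras.

Section~\ref{sec:basic} contains general facts and the proof of
Theorem~\ref{thm:main}(2). Section~\ref{sec:towers} reduces
Theorem~\ref{thm:main}(1) to groups acting on trees.
Sections~\ref{sec:filling} and~\ref{sec:completion} prepare the two
steps above, and Section~\ref{sec:induction} carries them out.
Sections~\ref{sec:semiprime} and~\ref{sec:applications} prove
Theorems~\ref{thm:irreducible} and~\ref{thm:applications}.

\section{Linear separability}\label{sec:basic}

This section collects closure properties, introduces completions, and
proves Theorem~\ref{thm:main}(2). The field $k$ is fixed, and
$\Ind_B^GE=kG\otimes_{kB}E$.

\subsection{Closure properties and completions}

\begin{lemma}[Basic properties]\label{lem:basic}
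\leavevmode
\begin{enumerate}
\item A cofinite submodule of a finitely generated $kG$-module is
finitely generated.
\item If $W$ is a finite-dimensional subspace of a residually
finite-dimensional module, some cofinite submodule meets $W$ in zero.
\item Abelian groups are linearly separable.
\item Linear separability passes to finitely generated subgroups and to
overgroups of finite index.
\item In a linearly separable group, every finitely generated subgroup
is an intersection of subgroups of finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A finite-dimensional module is finitely presented by the action of
the generators of $G$ on a basis.

(2) Take a cofinite submodule whose intersection with $W$ has least
dimension.

(3) Let $0\ne m\in M$, and let $\mathfrak m$ be a maximal ideal
containing the annihilator of $m$. Krull's intersection theorem gives
$m\notin\mathfrak m^nM$ for some $n$, and $M/\mathfrak m^nM$ is
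finite-dimensional.

(4) Let $H\le G$. A finitely presented $kH$-module $M$ embeds in the
finitely presented module $\Ind_H^GM$. If the index is finite, a
finitely presented $kG$-module $M$ is finitely presented over $kH$.
Each $H$-map from $M$ to a finite-dimensional module $V$ then factors
through a $G$-map $M\to\Hom_{kH}(kG,V)$.

(5) Let $B$ be the subgroup and $g\notin B$. The module $k[G/B]$ is
finitely presented. Hence some finite-dimensional representation has a
vector $v$ fixed by $B$ and not by $g$. The representation, the vector
and the inverse of a nonzero coordinate of $gv-v$ are defined over a
finitely generated subring of $k$. Reduce modulo a maximal ideal of
this subring. The residue field is finite, so the stabilizer of the
reduced vector has finite index. It contains $B$ but not $g$.
\end{proof}

For a finitely generated module $M$, let $\widehat M$ be the inverse
limit of its finite-dimensional quotients. If $M$ is residually
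finite-dimensional, put $\Omega(M)=\widehat M/M$. We use the fact that
inverse limits are exact on directed systems of finite-dimensional
vector spaces.

\begin{lemma}[Exactness]\label{lem:exact}
Let $G$ be linearly separable, $M$ a finitely presented module and $L$
a finitely generated submodule. Then the following sequences are exact:
\[
 0\to\widehat L\to\widehat M\to\widehat{M/L}\to0,\qquad
 0\to\Omega(L)\to\Omega(M)\to\Omega(M/L)\to0 .
\]
\end{lemma}

\begin{proof}
If $L_0$ is a cofinite submodule of $L$, then $M/L_0$ is finitely
presented by Lemma~\ref{lem:basic}(1). Applying
Lemma~\ref{lem:basic}(2) to $L/L_0$ gives a cofinite $M_0\subseteq M$
with $M_0\cap L=L_0$. So the first sequence is the inverse limit of the
sequences $0\to L/(L\cap M_0)\to M/M_0\to M/(L+M_0)\to0$. The second
follows from the snake lemma.
\end{proof}

For $c\in G$ of infinite order, put $\Lambda_c=k[c,c^{-1}]$. This is a
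principal ideal domain. The term \emph{$c$-torsion} means torsion over
$\Lambda_c$.

\begin{lemma}[Splitting]\label{lem:split}
Let $M$ be finitely generated and residually finite-dimensional. Let
$X\subseteq M$ be a finite-dimensional $\Lambda_c$-submodule such that
$\widehat M/X$ is $c$-torsion-free. Then $X$ maps isomorphically onto a
$\Lambda_c$-direct summand of every sufficiently large
finite-dimensional quotient of $M$.
\end{lemma}

\begin{proof}
Choose $0\ne f_0\in\Lambda_c$ with $f_0X=0$, and let $f$ divide $f_0$.
As the quotient $V$ grows, the preimage of $fV$ in $X$ decreases. The
intersection of these preimages is $X\cap f\widehat M$, by exactness of
inverse limits, and this equals $fX$ by hypothesis. Up to units there
are finitely many $f$. So for large $V$ the preimage is $fX$ for all of
them. Then $X$ embeds in $V/f_0V$ as a pure submodule. A pure submodule
of a module of finite length over a principal ideal domain is a direct
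summand. Thus $X$ is a retract of $V/f_0V$, and hence of $V$.
\end{proof}

\subsection{The obstruction}

\begin{example}[Two generators and a central element]\label{ex:product}
Let $F_2$ be free on $x,y$. Take $\Lambda=k[z,z^{-1}]$ and $p=z-1$, or
take $\Lambda=\Z$ and $p$ a prime. Let $M$ be the $\Lambda F_2$-module
with one generator $u$ and relations
\[
 pxu=u=pyu .
\]
Then $(x-y)u$ is nonzero, but it vanishes in every quotient of finite
length over $\Lambda$. Hence $F_2\times\Z$ is not linearly separable,
and $\Z F_2$ has a finitely presented module that is not residually
finite.
\end{example}

\begin{proof}
A quotient of finite length is the direct sum of a submodule on which
$p$ is nilpotent and one on which $p$ is invertible. In the first,
$u=p^nx^nu=0$ for large $n$. In the second, $xu=yu$.

Now let $F_2$ act on $\Lambda[1/p]\oplus\Lambda[1/p]/\Lambda$ by
\[
 x(a,b)=(a/p,\,b),\qquad y(a,b)=(a/p,\,b+a/p).
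\]
The vector $u=(1,0)$ satisfies the relations, and
$(x-y)u=(0,-1/p)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By B.~Baumslag \cite{BB}, a finitely generated residually free group
that is not a limit group contains $F_2\times\Z$. Apply
Example~\ref{ex:product} and Lemma~\ref{lem:basic}(4).
\end{proof}

\section{Towers and trees of modules}\label{sec:towers}

This section embeds every limit group in a group with a convenient
action on a tree, and decomposes modules along that tree. Our reference
for Bass--Serre theory is \cite{Serre}.

\subsection{Towers}

An element acting on a tree without inversions is \emph{hyperbolic} if
it fixes no vertex. It then translates a unique line, its \emph{axis}.
We call the stabilizer of an axis an \emph{axial subgroup}.

\begin{definition}[Towers]\label{def:tower}
A \emph{tower of height $0$} is a finitely generated free group acting
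on its Cayley tree. Let $H$ be a tower of height $h$. Choose $r\ge1$
axes in distinct $H$-orbits, with stabilizers $C_1,\ldots,C_r$, and put
$A_j=C_j\times\Z^{n_j}$ with $n_j\ge1$. The group $G$ obtained by
amalgamating each $A_j$ with $H$ along $C_j$, acting on its
Bass--Serre tree, is a \emph{tower of height $h+1$}.
\end{definition}

We denote the tree of $G$ by $T$. At positive height it has a vertex
$o$ with stabilizer $H$, and edges $e_j$ with stabilizers $C_j$ joining
$o$ to vertices $o_j$ with stabilizers $A_j$. We call the translates of
$o$ \emph{central} and the other vertices \emph{abelian}. The two types
alternate along every path.

\begin{lemma}[Geometry of towers]\label{lem:geometry}
Let $G$ be a tower.
\begin{enumerate}
\item The group $G$ is torsion-free. No nontrivial element fixes two
edges at a central vertex, or a path of length three.
\item Every axial subgroup is infinite cyclic, and its nontrivial
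elements are hyperbolic with the given axis. In particular, the
stabilizers of distinct axes intersect trivially.
\item Given finitely many orbits of axes, there is $\delta$ such that
any two distinct axes in these orbits share at most $\delta$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the height. Part~(1) is clear at height $0$. At
positive height, elements of finite order fix a vertex, so they are
trivial. The edges at $o$ correspond to the $H$-translates of the chosen
axes of $H$ and have the same stabilizers. So (2) for $H$ gives the
assertion on pairs of edges. A path of length three contains such a
pair.

By (1), an axial subgroup acts faithfully on its axis and contains no
reflection. This gives (2).

For (3), let $a,b$ generate the stabilizers of two axes and translate
their common segment in the same direction. Suppose the length of this
segment exceeds the sum of the translation lengths by at least three.
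Then $a^{-1}b^{-1}ab$ fixes a path of length three, so $a$ and $b$
commute. Their axes therefore coincide.
\end{proof}

\begin{proposition}[Embedding]\label{prop:embed}
Every limit group embeds in a tower.
\end{proposition}

\begin{proof}
Kharlampovich and Myasnikov \cite{KM} proved that every limit group
embeds in a group obtained from a finitely generated free group by
finitely many steps
\[
 G\longmapsto G^*=G*_Z(Z\times\langle t\rangle),
\]
where $Z$ is the centralizer of an element $g\ne1$; see also \cite{CG}.
We show that $G^*$ is a tower if $G$ is.

Let $G_0\subset\cdots\subset G_h=G$ be the stages of $G$. After
conjugation, one of the following holds.
\begin{enumerate}
\item[(a)] The element $g$ lies in an abelian vertex group $A$ of some
stage $G_p$.
\item[(b)] The element $g$ is hyperbolic in some stage $G_{p-1}$, with
$1\le p\le h+1$, and its axis is not in an orbit used to construct
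$G_p$.
\end{enumerate}
In case~(a), $g$ fixes only one abelian vertex by
Lemma~\ref{lem:geometry}(1), so its centralizer in $G_p$ is $A$. In
case~(b), its centralizer in $G_{p-1}$ is its axial subgroup. At each
later stage $g$ fixes the vertex $o$ and no edge, so the centralizer
does not grow. Thus $Z$ is $A$ or that axial subgroup.

If $p=h+1$, we are done. Otherwise put
$G_l^*=G_l*_Z(Z\times\langle t\rangle)$ for $p\le l\le h$. Then $G_p^*$
is a tower: we have raised the rank of $A$ or chosen one more axis.
Suppose that $G_l^*$ is a tower, and let $C_j$ be the axial subgroups
used to construct $G_{l+1}$. The retraction $\rho\colon G_l^*\to G_l$
killing $t$ maps vertex groups into vertex groups. So a generator $c$
of $C_j$ remains hyperbolic in $G_l^*$. If $c=z^n$ in $G_l^*$, then
$c=\rho(z)^n$ with $\rho(z)\in C_j$, so $n=\pm1$. Thus $C_j$ is axial in
$G_l^*$. The retraction also shows that the $C_j$ remain pairwise
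nonconjugate. Hence $G_{l+1}^*$ is a tower.
\end{proof}

\subsection{Tree decompositions}

Let $G$ be a tower, and orient $T$ invariantly. A \emph{system}
consists of vector spaces $M_v$ and $M_e$ for the vertices and edges of
$T$, maps $M_e\to M_v$ for incident pairs, and a compatible action of
$G$. The difference of the two maps on each edge is a homomorphism of
$kG$-modules
\[
 \partial\colon\bigoplus_eM_e\longrightarrow\bigoplus_vM_v .
\]
Write $H_0$ for its cokernel and $H_1$ for its kernel. A system is
\emph{finite} if every $M_v$ is finitely presented over $kG_v$ and
every $M_e$ is finitely generated over $kG_e$. It is \emph{injective}
if all maps $M_e\to M_v$ are injective. A \emph{tree decomposition} of
a module $M$ is a finite injective system with $H_0=M$.

In an injective system, the boundary of a nonzero $1$-chain is nonzero
at each leaf of its support, and there are at least two leaves. Hence
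$H_1=0$ and each $M_v$ embeds in $H_0$. For a subtree $S$, put
$M_S=\sum_{v\in S}M_v\subseteq H_0$. If removing an edge $e$ leaves the
subtrees $T^+$ and $T^-$, then
\begin{equation}\label{eq:half}
 M_{T^+}\cap M_{T^-}=M_e .
\end{equation}
Indeed, suppose that $0$-chains $a^\pm$ on $T^\pm$ satisfy
$a^+-a^-=\partial b$. Restricting this equation to $T^+$ shows that
$a^+$ and $\pm b_e$ have the same class.

\begin{lemma}[Existence]\label{lem:tree}
Every finitely presented module $M$ over a tower has a tree
decomposition. Finitely many given elements of $M$ can be placed in
prescribed vertex or edge spaces.
\end{lemma}

\begin{proof}
Write $M=(kG)^n/N$. Begin with the system that has free modules of rank
$n$ on one orbit of vertices and is zero elsewhere. Its $H_0$ is
$(kG)^n$.

Let $x\in M_u$, and let $e$ join $u$ to $v$. Adjoin free generators to
$M_e$ and $M_v$, equivariantly, and map the new generator of $M_e$ to
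$x$ and to the new generator of $M_v$. This leaves $H_0$ unchanged and
represents the class of $x$ at $e$ and at $v$. Every element of $H_0$
is a finite sum of elements of vertex spaces. So finitely many such
moves represent it at any chosen vertex or edge. Do this for lifts of
the given elements and for generators of $N$, placing the latter at a
vertex. Dividing by these generators gives a finite system with
$H_0=M$.

The rings $kG_e$ are Noetherian, so each kernel of $M_e\to M$ is
finitely generated. Divide the edge spaces by these kernels, and the
vertex spaces by the submodules that their images generate. The system
remains finite and $H_0$ is unchanged. Now every composite
$M_e\to M_v\to M$ is injective.
\end{proof}

The case of free groups is classical. We include the proof because the
induction starts from it.

\begin{lemma}[Free groups]\label{lem:free}
Let $G$ be a tower of height $0$, and let $M$ have a tree
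decomposition. Some homomorphism from $M$ to a finite-dimensional
module is injective on all vertex spaces. Consequently, virtually free
groups are linearly separable.
\end{lemma}

\begin{proof}
Let $V=M_1$, which is finite-dimensional. For a free generator $s$, let
$e$ join $1$ to $s$. Then $s$ maps the subspace $s^{-1}M_e$ of $V$
isomorphically onto the subspace $M_e$. Extend each of these maps to an
automorphism of $V$. This makes $V$ a module, and the identity of $M_1$
extends to a homomorphism $M\to V$. The last assertion follows from
Lemmas~\ref{lem:tree} and~\ref{lem:basic}(4).
\end{proof}

\section{Filling}\label{sec:filling}

This section shows that relations which are long in the direction of an
axis can be imposed without causing any further collapse.

\begin{theorem}[Filling]\label{thm:filling}
Let $G$ be a tower, and let $\ell_1,\ldots,\ell_s$ be axes in distinct
orbits, with stabilizers $Z_1,\ldots,Z_s$. Let $M$ be a finitely
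presented module and $E_j\subseteq M$ finitely generated
$kZ_j$-submodules. There are finite-dimensional subspaces
$W_j\subseteq E_j$ with the following property. If $K_j\subseteq E_j$
are $kZ_j$-submodules with $K_j\cap W_j=0$, then the natural map
\[
 \bigoplus_j\Ind_{Z_j}^GK_j\longrightarrow M
\]
is injective, and its image meets each $E_j$ exactly in $K_j$.
\end{theorem}

\begin{proof}
We use induction on the height. Choose a vertex $w_j\in\ell_j$, abelian
if the height is positive, and a finite-dimensional subspace $U_j$
generating $E_j$. Take a tree decomposition with $U_j\subseteq M_{w_j}$.
Then $E_j\subseteq M_{\ell_j}$.

\emph{Finite-dimensional windows.} We claim that $E_j\cap M_\sigma$ is
finite-dimensional for every finite segment $\sigma\subseteq\ell_j$. At
height $0$ the space $M_\sigma$ is itself finite-dimensional.

At positive height, let $e,e'$ be distinct edges at $o$. Apply the
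inductive hypothesis to the $kH$-module $M_o$, the axes used to
construct $G$, and the edge spaces $M_{e_i}$. By
Lemma~\ref{lem:basic}(2) and~(3), we may take cofinite submodules in the
role of the $K_j$. The conclusion gives a cofinite subspace of $M_e$
that meets $M_{e'}$ in zero. So $M_e\cap M_{e'}$ is finite-dimensional.
By translation, this holds at every central vertex.

Drop the index $j$ and let $c$ generate $Z$. Choose $n$ with
$\sigma\subseteq[c^{-n}w,c^nw]$. Write $x\in E\cap M_\sigma$ as
$x_-+x_0+x_+$, where the three terms lie in the sums of the spaces
$c^iU$ over $i<-n$, $|i|\le n$ and $i>n$. The equation
$x_+=x-x_0-x_-$ and \eqref{eq:half} show that $x_+\in M_e$ for every
edge $e$ of $[c^nw,c^{n+1}w]$. The first two of these edges meet at a
central vertex. So $x_+$ lies in a fixed finite-dimensional space. The
same holds for $x_-$, and clearly for $x_0$. This proves the claim.

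Take $\delta$ from Lemma~\ref{lem:geometry}(3). Choose a finite segment
$\sigma_j\subseteq\ell_j$ containing a $Z_j$-translate of every segment
of $\ell_j$ of length at most $3\delta$. Put
$W_j=E_j\cap M_{\sigma_j}$, and let the $K_j$ be as in the statement.

\emph{Long supports.} For an axis $\ell=g\ell_j$, put $E_\ell=gE_j$ and
$K_\ell=gK_j$. These spaces do not depend on the choice of $g$. Both
assertions follow once we exclude relations
\begin{equation}\label{eq:relation}
 x_{\ell_0}+\sum_{\ell\in\mathcal L}x_\ell=0,\qquad
 x_{\ell_0}\in E_{\ell_0},\quad 0\ne x_\ell\in K_\ell,
\end{equation}
where $\ell_0$ is one of these axes and $\mathcal L$ is a nonempty
finite set of the others. For $\ell\in\mathcal L$, choose a shortest
segment $\tau_\ell\subseteq\ell$ with $x_\ell\in M_{\tau_\ell}$. Its
length exceeds $3\delta$, because $K_j$ is $Z_j$-invariant and misses
$W_j$.

\emph{An extremal vertex.} Among all vertices of all the $\tau_\ell$,
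choose a vertex $v$ farthest from $\ell_0$. Consider any $\tau_\ell$
containing $v$. Traversed from one end, it approaches $\ell_0$, follows
$\ell_0$ for at most $\delta$ edges, and then moves away; some of these
parts may be empty. So $v$ is an endpoint. Starting from $v$, suppose
the segment approaches $\ell_0$ for $a$ edges. By the choice of $v$, it
later moves away for at most $a$ edges. Hence $3\delta<2a+\delta$, and
$a>\delta$.

Two such segments would therefore share the first $\delta+1$ edges of
the geodesic from $v$ to $\ell_0$. So only one segment $\tau_\ell$
contains $v$. Let $e$ be its edge at $v$, and let $T^-$ be the side of
$e$ not containing $v$. The axis $\ell_0$ and all the other segments
lie in $T^-$. Thus \eqref{eq:relation} gives $x_\ell\in M_{T^-}$.

Write $x_\ell=x'+x''$ with $x'\in M_{\tau_\ell\setminus\{v\}}$ and
$x''\in M_v$. Then $x''\in M_{T^-}$, so $x''\in M_e$ by
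\eqref{eq:half}. It follows that
$x_\ell\in M_{\tau_\ell\setminus\{v\}}$, contrary to the choice of
$\tau_\ell$.
\end{proof}

\section{Completions along hyperbolic elements}\label{sec:completion}

This section verifies the hypothesis of Lemma~\ref{lem:split} for
hyperbolic elements. Throughout, $G$ is a tower that is assumed to be
linearly separable, and $c\in G$ is hyperbolic.

\begin{lemma}[Virtually free quotients]\label{lem:vfree}
Let $B$ be the stabilizer of a vertex, and let $g_1,\ldots,g_s$ lie in
distinct double cosets $\langle c\rangle g_jB$. There is a virtually
free quotient $Q$ of $G$ in which $\bar B$ is finite, $\bar c$ has
infinite order, and the double cosets
$\langle\bar c\rangle\bar g_j\bar B$ are distinct.
\end{lemma}

\begin{proof}
Let $B=G_v$, let $w$ lie on the axis of $c$, and put
$n_0=2\max_jd(w,g_jv)$. Let $S$ be a finite subtree containing $w$,
$c^2w$ and all $c^ng_jv$ with $|n|\le n_0$. By
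Lemma~\ref{lem:basic}(5), applied to the vertex stabilizers, there is a
normal subgroup $N$ of finite index such that $S$ embeds in
$N\backslash T$.

Let $N_0$ be generated by the elements of $N$ that fix a vertex. It is
normal in $G$. The quotient $\overline T=N_0\backslash T$ is a tree, and
$N/N_0$ is the fundamental group of the finite graph $N\backslash T$
\cite[I.5.4]{Serre}. So $Q=G/N_0$ is virtually free, it acts on
$\overline T$, and $\bar B$ is finite.

The subtree $S$ embeds in $\overline T$. Hence
$d(\bar w,\bar c^{\,2}\bar w)=2d(\bar w,\bar c\bar w)>0$, which gives
$d(\bar w,\bar c^{\,n}\bar w)\ge|n|$ for all $n$. Suppose that
$\bar g_j\in\bar c^{\,n}\bar g_l\bar B$. Then
$\bar g_j\bar v=\bar c^{\,n}\bar g_l\bar v$, and the triangle inequality
gives $|n|\le n_0$. Thus $g_jv$ and $c^ng_lv$ both lie in $S$. They are
therefore equal, and $j=l$.
\end{proof}

Call a module \emph{elliptic} if it is a finite direct sum of modules
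$\Ind_B^GE$, with $B$ a vertex stabilizer and $E$ finitely generated.
Since $\langle c\rangle$ acts freely on $G/B$, elliptic modules are free
over $\Lambda_c$.

\begin{lemma}[Elliptic modules]\label{lem:elliptic}
If $M$ is elliptic and residually finite-dimensional, then $\Omega(M)$
is $c$-torsion-free.
\end{lemma}

\begin{proof}
We may assume $M=\Ind_B^GE$. Let $0\ne f\in\Lambda_c$ and
$y\in\widehat M$, and suppose that $m=fy$ lies in $M$. We must show
$y\in M$.

\emph{Comparison maps.} Let $\phi\colon M\to V$ be a finite-dimensional
quotient, and let $Q$ be a quotient as in Lemma~\ref{lem:vfree}. Put
$\beta=\sum_{b\in\bar B}b\in kQ$, and let $G$ act diagonally on
$V\otimes kQ$. There is a homomorphism
\[
 \theta\colon M\longrightarrow V\otimes kQ,\qquad
 \theta(g\otimes e)=\phi(g\otimes e)\otimes\bar g\beta .
\]
The left and right completions of $kQ$ coincide, since cofinite
one-sided ideals contain cofinite two-sided ideals. The map $\theta$
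extends to $\hat\theta\colon\widehat M\to V\otimes\widehat{kQ}$.

As a $\Lambda_c$-module, $V\otimes kQ$ is free on $\bigoplus_qV\otimes q$,
where $q$ runs over representatives of the cosets
$\langle\bar c\rangle q$. So $f$ acts injectively on it. This action is
an endomorphism of a finite free \emph{right} $kQ$-module. The group $Q$
is linearly separable by Lemma~\ref{lem:free}. Applying
Lemma~\ref{lem:exact} for right modules to the image of $f$, we find
that
\begin{equation}\label{eq:injective}
 f\text{ is injective on }V\otimes\widehat{kQ}
 \text{ and on }(V\otimes\widehat{kQ})/(V\otimes kQ).
\end{equation}

\emph{Reduction to $m=0$.} Choose $g_1,\ldots,g_s$ in distinct double
cosets and a finite-dimensional $W\subseteq E$ such that $m$ lies in
$M_0=\bigoplus_j\Lambda_c(g_j\otimes W)$. Choose $\phi$ injective on
$1\otimes W$, and choose $Q$ for these $g_j$. By \eqref{eq:injective},
$\theta(m)\in f(V\otimes kQ)$.

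For $b\in\bar B$, the element $\bar g_jb$ lies in
$\langle\bar c\rangle\bar g_l$ only if $j=l$ and $b=1$. Indeed, the
double cosets are distinct, $b$ has finite order, and
$\langle\bar c\rangle$ is torsion-free. Project $V\otimes kQ$ onto the
summands belonging to the cosets $\langle\bar c\rangle\bar g_j$. The
composite with $\theta$ sends $g_j\otimes e$ to
$\phi(g_j\otimes e)\otimes\bar g_j$. It therefore maps a basis of the
free $\Lambda_c$-module $M_0$ to part of a basis. So $\theta|_{M_0}$ is
a split injection, and $m\in fM_0$. Subtracting an element of $M_0$ from
$y$, we may assume that $fy=0$.

\emph{Vanishing of $y$.} Now let $\phi$ be arbitrary. By
\eqref{eq:injective}, $\hat\theta(y)=0$. The map $\theta$ takes values
in $V\otimes kQ\beta$, and $\widehat{kQ\beta}$ embeds in $\widehat{kQ}$
by Lemma~\ref{lem:exact}. So $y$ already maps to zero in
$V\otimes\widehat{kQ\beta}$. Since $kQ\beta\cong k[Q/\bar B]$, there is
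an invariant functional $\epsilon$ on $kQ\beta$ with
$\epsilon(\beta)=1$, and $\phi=(1\otimes\epsilon)\theta$. Thus $y$ maps
to zero in $V$. As $\phi$ was arbitrary, $y=0$.
\end{proof}

\begin{definition}[Layered modules]\label{def:layered}
A finitely presented module $M$ over a tower is \emph{layered} if it
has finitely generated submodules $N_1\subseteq N_2\subseteq N_3$ such
that $N_1$ and $N_2/N_1$ are elliptic, $N_3/N_2$ embeds in a finitely
presented elliptic module, and $M/N_3$ is finite-dimensional.
\end{definition}

\begin{proposition}[Torsion in completions]\label{prop:torsion}
If $M$ is layered, its $c$-torsion submodule is finite-dimensional and
$\Omega(M)$ is $c$-torsion-free.
\end{proposition}

\begin{proof}
The module $N_3$ is $c$-torsion-free, so the torsion embeds in $M/N_3$.
By Lemma~\ref{lem:exact}, $\Omega(M)$ has a filtration with factors
$\Omega(N_1)$, $\Omega(N_2/N_1)$ and $\Omega(N_3/N_2)$. The same lemma
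embeds the last factor in $\Omega(I)$ for a finitely presented elliptic
module $I$. The modules $N_1$, $N_2/N_1$ and $I$ are contained in
finitely presented modules, so they are residually finite-dimensional.
Apply Lemma~\ref{lem:elliptic} to each.
\end{proof}

\section{The Nullstellensatz}\label{sec:induction}

This section proves Theorem~\ref{thm:main}(1). The induction carries
the filtration of Definition~\ref{def:layered} along with linear
separability.

\begin{theorem}[Modules over towers]\label{thm:tower}
Every tower $G$ is linearly separable, and every finitely presented
$kG$-module is layered.
\end{theorem}

\begin{proof}
Let $M$ be finitely presented and $0\ne m\in M$. We construct:
\begin{itemize}
\item an elliptic submodule $N_1\subseteq M$;
\item a tree decomposition of $M'=M/N_1$;
\item a homomorphism $\phi$ from $M'$ to a finite-dimensional module
$V$ that is injective on all edge spaces and does not kill the image of
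$m$.
\end{itemize}

\emph{These data suffice.} They show that $m$ survives in a
finite-dimensional quotient. The map $\phi$ also induces a morphism
from the exact sequence
$0\to\bigoplus_eM'_e\to\bigoplus_vM'_v\to M'\to0$ to the exact sequence
$0\to\bigoplus_eV\to\bigoplus_vV\to V\to0$ of the constant system. The
snake lemma gives an exact sequence
\[
 0\longrightarrow\bigoplus_v(M'_v\cap\ker\phi)
 \longrightarrow\ker\phi\longrightarrow\bigoplus_eV/\phi(M'_e).
\]
The first term is elliptic by Lemma~\ref{lem:basic}(1). The last is
finitely presented and induced from edge stabilizers, hence elliptic.
Let $N_2$ and $N_3$ be the preimages in $M$ of the first two terms. They
are finitely generated, so $M$ is layered.

At height $0$, take $N_1=0$ and use Lemmas~\ref{lem:tree}
and~\ref{lem:free}. At positive height we use the notation of
Definition~\ref{def:tower} and assume the theorem for $H$. Let $c_j$
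generate $C_j$.

\emph{Making the abelian vertex spaces finite-dimensional.} Take a tree
decomposition of $M$ with $m\in M_{e_1}$. Apply
Theorem~\ref{thm:filling} to the $kH$-module $M_o$ and its
$kC_j$-submodules $E_j=M_{e_j}$. Enlarge the resulting spaces $W_j$ so
that $m\in W_1$. By Lemma~\ref{lem:basic}(2) and~(3), there are cofinite
$kA_j$-submodules $J_j\subseteq M_{o_j}$ with $J_j\cap W_j=0$. Put
\[
 K_j=J_j\cap E_j,\qquad J=\sum_jkH\cdot K_j\subseteq M_o .
\]
By Theorem~\ref{thm:filling}, $J\cong\bigoplus_j\Ind_{C_j}^HK_j$ and
$J\cap E_j=K_j$.

The spaces $J$, $J_j$ and $K_j$ define a subsystem. The quotient system
is finite and injective, with spaces
\[
 P=M_o/J,\qquad D_j=M_{o_j}/J_j,\qquad E'_j=E_j/K_j .
\]
Here $D_j$ and $E'_j$ are finite-dimensional, and $m$ has nonzero image
in $E'_1$. Since $H_1$ vanishes for the quotient system, $H_0$ of the
subsystem is a submodule $N_1$ of $M$, and the quotient system is a
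tree decomposition of $M'=M/N_1$. In the subsystem, $\partial$ maps the
sum of the edge spaces isomorphically onto the sum of the central
vertex spaces. Hence $N_1\cong\bigoplus_j\Ind_{A_j}^GJ_j$ is elliptic.

\emph{Absorbing the torsion.} Let $U_j$ be the $c_j$-torsion submodule
of $P$. It contains $E'_j$, and it is finite-dimensional by
Proposition~\ref{prop:torsion} for $H$. Form the pushout of the
$kA_j$-modules
\[
 D_j\longleftarrow\Ind_{C_j}^{A_j}E'_j\longrightarrow
 \Ind_{C_j}^{A_j}U_j .
\]
It contains $D_j$, with quotient $\Ind_{C_j}^{A_j}(U_j/E'_j)$, so $U_j$
also embeds in it. By Lemma~\ref{lem:basic}(2) and~(3), it has a
finite-dimensional quotient $X_j$ in which $D_j$ and $U_j$ both embed.
These two embeddings agree on $E'_j$.

Next let $P^+$ be the pushout of the $kH$-modules
\[
 P\longleftarrow\bigoplus_j\Ind_{C_j}^HU_j\longrightarrow
 \bigoplus_j\Ind_{C_j}^HX_j .
\]
It is finitely presented and contains $P$, with quotient
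$\bigoplus_j\Ind_{C_j}^H(X_j/U_j)$. Hence $X_j$ embeds in $P^+$, and
$X_j\cap P=U_j$. By Lemma~\ref{lem:geometry}(2), $C_j$ acts freely on
the cosets $hC_i$ other than $C_j$ itself. So, over $kC_j$, the module
$P^+/X_j$ is an extension of a free module by $P/U_j$. It is therefore
$c_j$-torsion-free.

\emph{Extending the action.} By Proposition~\ref{prop:torsion} for $H$,
the module $\Omega(P^+)$ is $c_j$-torsion-free. Hence so is
$\widehat{P^+}/X_j$. Lemma~\ref{lem:split} gives one finite-dimensional
quotient $V$ of $P^+$ in which every $X_j$ embeds, with decompositions
\[
 V=X_j\oplus Y_j\qquad\text{over }kC_j .
\]
Let $A_j$ act on $X_j$ as given, and on $Y_j$ through the projection
$A_j\to C_j$. This extends the action of $C_j$, so $V$ becomes a
$kG$-module. The maps $P\to V$ and $D_j\to X_j\subseteq V$ agree on
$E'_j$. They therefore define a homomorphism $\phi\colon M'\to V$. It is
injective on each $E'_j$, and in particular it does not kill the image
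of $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Combine Proposition~\ref{prop:embed}, Theorem~\ref{thm:tower} and
Lemma~\ref{lem:basic}(4). Surface groups and finitely generated Fuchsian
groups have subgroups of finite index that are free or orientable
surface groups.
\end{proof}

\section{Semiprime modules}\label{sec:semiprime}

This section proves Theorem~\ref{thm:irreducible}. We use filling to
make a given element generate a nonzero quotient. Let $L$ be a
nonabelian limit group, and put $R=kL$.

Embed $L$ in a tower $G$ of least possible height. Then $L$ fixes no
vertex, since otherwise it would be abelian or would embed in a lower
tower. Being finitely generated, it contains a hyperbolic element
\cite[I.6.5]{Serre}. Let $Z$ be the corresponding axial subgroup of $G$.
Write $Z\cap L=\langle c\rangle$ and $\Lambda=\Lambda_c$.

\begin{lemma}[Filling over a limit group]\label{lem:subfilling}
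Let $M$ be a finitely presented $R$-module. Its $c$-torsion is
finite-dimensional. Every finitely generated $\Lambda$-submodule
$E\subseteq M$ has a finite-dimensional subspace $W$ such that
\[
 RK\cong R\otimes_\Lambda K,\qquad RK\cap E=K
\]
for every $\Lambda$-submodule $K\subseteq E$ with $K\cap W=0$.
\end{lemma}

\begin{proof}
Embed $M$ in $\widetilde M=\Ind_L^GM$. The first assertion follows from
Theorem~\ref{thm:tower} and Proposition~\ref{prop:torsion}.

Let $g_1,\ldots,g_s$ represent $Z/\langle c\rangle$. They lie in
distinct cosets of $L$, so $E$ generates the $kZ$-submodule
$\widetilde E=\bigoplus_ig_i\otimes E$. The finite-dimensional subspace
of $\widetilde E$ given by Theorem~\ref{thm:filling} lies in
$\bigoplus_ig_i\otimes W$ for some finite-dimensional $W\subseteq E$. If
$K\cap W=0$, the theorem applies to
$\widetilde K=\bigoplus_ig_i\otimes K$. Thus $kG\otimes_\Lambda K$
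embeds in $\widetilde M$ and meets $\widetilde E$ in $\widetilde K$.
Both assertions follow by restriction to $R\otimes_\Lambda K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irreducible}]
(1) Finite-dimensional submodules of $M$ are $c$-torsion, so their sum
$D$ is finite-dimensional. Let $m\notin D$. Then $Rm$ is
infinite-dimensional, so it contains an element $m_0$ that is not
$c$-torsion. Apply Lemma~\ref{lem:subfilling} to $E=\Lambda m_0$ and
$K=(c^d-1)E$, with $d$ large. This shows that
\begin{equation}\label{eq:freesub}
 Rm\text{ contains a copy of }R\qquad(m\notin D).
\end{equation}
The group $L$ is torsion-free and nonabelian, so $\langle c\rangle$ has
infinite index. Hence $Rm$ has infinite rank over $\Lambda$.

Let $u_1,\ldots,u_n$ generate $M$. Choose $w_0,\ldots,w_n\in Rm$ that
are $\Lambda$-linearly independent modulo $\sum_i\Lambda u_i$. Put
$z_0=w_0$ and $z_i=u_i+w_i$ for $i\ge1$. These elements form a basis of
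a free $\Lambda$-module $E$. Take $W$ from Lemma~\ref{lem:subfilling}.
For large $d$, the $\Lambda$-linear map
\[
 E\longrightarrow\Lambda,\qquad z_i\longmapsto c^{id},
\]
is injective on $W$. Let $K$ be its kernel.

The module $M/RK$ is finitely presented. It is nonzero, because it
contains $E/K\cong\Lambda$. In it we have $u_i=c^{id}w_0-w_i\in Rm$, so
it is generated by $m$. By Theorem~\ref{thm:main} it has a nonzero
finite-dimensional quotient, and hence a finite-dimensional simple one.
The image of $m$ generates this simple module.

(2) We split off $D$ by the argument of \cite[Lemma~5.3]{C}. Let $M$ be
semiprime and put $\mathfrak a=\Ann(D)$. This ideal is cofinite, and it
is semiprime by \cite[Lemma~2.5]{C}. So $M/\mathfrak aM$ is a
finite-dimensional semisimple module. Since $D\cap\mathfrak aM=0$, the
module $D$ embeds in it as a direct summand. Thus $D$ is semisimple and
$M=D\oplus M_1$ for some submodule $M_1$.

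By \eqref{eq:freesub}, every nonzero submodule of $M_1$ is faithful. So
$M_1$ is zero or prime, and $M$ is a finite direct sum of prime modules.
The simple summands of $D$ detect the nonzero elements of $D$, and
part~(1) detects all other nonzero elements of $M$.

(3) Let $N'$ be the right-hand side of the formula. It is the
intersection of the cofinite maximal submodules containing $N$. It is
semiprime by \cite[Lemma~2.4]{C}, so $\rad N\subseteq N'$. Part~(1),
applied to $R^n/N$, shows that $N'/N$ is finite-dimensional. Hence
$\rad N/N$ is finite-dimensional and $\rad N$ is finitely generated.
Part~(2), applied to $R^n/\rad N$, now gives $N'\subseteq\rad N$.
\end{proof}

\section{Applications}\label{sec:applications}

This section derives Theorem~\ref{thm:applications} from
Theorem~\ref{thm:main}(1).

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
(1) Limit groups are finitely presented \cite{KM}, so $G$ is too. Given
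generators of $N$ and an element $p$, run two searches in parallel. The
first looks for an expression of $p$ in terms of the generators, with a
derivation from the relations of $G$. The second looks for a point
$(\pi,v)$ over $k$ at which the generators vanish and $p$ does not. By
\eqref{eq:nss}, exactly one search succeeds.

(2) The subshift is the dual space $\Hom_k(M,k)$ of a finitely presented
module $M$. A basic open set prescribes a functional on a
finite-dimensional subspace $W$ of $M$. Choose a finite-dimensional
quotient $V$ in which $W$ embeds, and extend the functional to $V$.
Since $V$ is finite, the resulting point has finite orbit.

(3) Let $M$ be finitely presented over $\Z G$, with no nonzero finite
quotient. Theorem~\ref{thm:main} over $\mathbb F_p$ gives $M=pM$ for
every prime $p$. If $\Q\otimes M\ne0$, the theorem over $\Q$ gives a
nonzero homomorphism from $M$ to a finite-dimensional rational
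representation. The representation and the homomorphism are defined over
some $\Z[1/s]$, and the homomorphism remains nonzero modulo almost every
prime. This is impossible. So $M$ is a torsion group. Being finitely
generated over $\Z G$, it is killed by a positive integer $n$. Hence
$M=nM=0$.

(4) We may assume that $f$ is cellular. Let $C_\bullet$ be the mapping
cone of the induced map on the cellular chains of the universal covers.
It is a finite complex of finite free $\Z G$-modules. Suppose that it is
not acyclic, and let $M=H_q(C_\bullet)$ be its lowest nonzero homology.
The complex splits below degree $q$. So $M$ is finitely presented, and
\[
 H_q\bigl(\Z[G/N]\otimes_{\Z G}C_\bullet\bigr)=\Z[G/N]\otimes_{\Z G}M
\]
for every normal subgroup $N$. By (3), the right-hand side is nonzero
for some $N$ of finite index. This contradicts the hypothesis. Thus $f$
induces isomorphisms on the homology of the universal covers, and
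Whitehead's theorem applies.
\end{proof}

\end{document}
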